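\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{letteredthm}{Theorem}
\renewcommand{\theletteredthm}{\Alph{letteredthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}

\def\bC{{\mathbb C}}
\def\bD{{\mathbb D}}
\def\bR{{\mathbb R}}
\def\bT{{\mathbb T}}
\def\bZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\area{{\mathrm{Area}}}
\def\rad{{\mathrm{Rad}}}
\def\eps{{\varepsilon}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Twisted Riemann maps and square pegs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that a rectifiable Jordan curve inscribes rectangles of all shapes.
This result, due to Asano and Ike, contains the main theorem of Greene and Lobb's \emph{Floer homology and square pegs}.
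In place of Floer homology or microlocal sheaves, the proof uses a deformation of the Riemann map, found by a mod $2$ degree argument, together with the length--area inequality.
\end{abstract}

\maketitle

\section{Introduction.}

Behind this paper lies a question raised by Toeplitz in 1911 \cite{toeplitz}, the Square Peg Problem:
\begin{center}
{\em Must a Jordan curve in the plane pass through the four vertices of some square?}
\end{center}

\noindent
More generally, for $0<\theta<\pi$, say that a curve in $\bC$ {\em inscribes a $\theta$-rectangle} if it contains four points
\[
m\pm\delta,\qquad m\pm e^{i\theta}\delta,\qquad \delta\neq 0.
\]
These are the vertices of a rectangle whose diagonals cross at angle $\theta$.
On smooth Jordan curves, Schnirelmann found squares \cite{schnirelmann}, and Greene and Lobb found $\theta$-rectangles for every $\theta$ \cite{GL1}.
Both problems are open for general Jordan curves; see \cite{matschke} for the history.

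\subsection{Shrinkout and action.}
Rectangles on smooth approximations to a curve $\gamma$ may collapse to a point in the limit.
Greene and Lobb call this {\em shrinkout}, and in \cite{GL2} they found a way to prevent it when $\gamma$ is rectifiable, that is, of finite length.
They assign an {\em action} to each inscribed rectangle and observe that under shrinkout the action approaches a multiple of the enclosed area $\area(\gamma)$.
The difficulty is then to keep the action away from these multiples.
They do so by building a Lagrangian Floer homology and studying its spectral invariants.
Write $\rad(\gamma)$ for half the diameter of $\gamma$.

\begin{thm}[{\cite[Theorem A]{GL2}}]
\label{thm:GL}
For a rectifiable Jordan curve $\gamma$, the angles $\theta$ such that $\gamma$ inscribes a $\theta$-rectangle include an interval $I\subset(0,\pi)$ with $|I|\ge\area(\gamma)/\rad(\gamma)^2$.
\end{thm}

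They later gave a shorter deduction \cite[Theorem B]{GL3}, which takes as input the same Floer theory and a triangle inequality for its spectral invariants.
Asano and Ike obtained every angle, for a class of curves containing the rectifiable ones, by sheaf quantization in a twisted Tamarkin category \cite{AI1}.
They report in \cite{AI2} that Guillermou obtained this result independently.

\subsection{Twisted Riemann maps.}
We replace these theories by one boundary value problem on the unit disc.
Given a nondecreasing function $\alpha$ with $\alpha(t+\pi)=\alpha(t)+\pi$, we ask for even holomorphic functions $m$ and $\delta$ such that
\[
f(t)=m(e^{it})+e^{i\alpha(t)}\delta(e^{it})
\]
lies on a given analytic Jordan curve and winds once around it.
Thus $m$ is the midpoint of the chord from $f(t+\pi)$ to $f(t)$, and $\delta$ is half of that chord, turned back through the angle $\alpha(t)$.
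For $\alpha(t)=t$ the solutions are the Riemann maps.
For every $\alpha$, a solution splits the enclosed area into two nonnegative terms:
\begin{equation}
\label{e:intro}
\area=\int_{\bD}\big(|m'|^2+|\delta'|^2\big)+\int_0^\pi|\delta|^2\,d\alpha .
\end{equation}
This identity yields both the existence of solutions and the bounds on the action.

\subsection{Square pegs.}
The outcome is a new proof of the theorem of Asano and Ike for rectifiable curves.

\begin{letteredthm}
\label{thm:main}
A rectifiable Jordan curve inscribes a $\theta$-rectangle for each $\theta\in(0,\pi)$.
\end{letteredthm}

\noindent
The isodiametric inequality says that $\area(\gamma)\le\pi\,\rad(\gamma)^2$ \cite{bieberbach}, so we recover Greene and Lobb's theorem in full.

\begin{cor*}
Theorem \ref{thm:GL} holds with $I=(0,\pi)$. In particular, rectifiable Jordan curves inscribe squares. \qed
\end{cor*}

\subsection{Overview of the proof.}
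Section \ref{sec:twisted} solves the boundary value problem by deforming the Riemann map.
The solutions form a compact set because, by \eqref{e:intro}, a weak limit of solutions can only lose area by losing all of it, and a normalization forbids that.
Section \ref{sec:actions} cuts the disc along circles centered at $1$ and defines the action of a cut as the part of \eqref{e:intro} that it cuts off.
In Section \ref{sec:inscriptions} we choose $\alpha$ to equal $0$ at one end and $\theta$ at the other end of a long family of cuts.
On one of these cuts $(m,\delta)$ is nearly constant, which gives an approximate $\theta$-rectangle.
If it shrinks out, then one side of the cut carries almost no area, and on either side this contradicts a normalization.

Beyond textbook analysis, we quote the boundary behavior of the Riemann map, the stability of the semi-Fredholm index, and Smale's mod $2$ degree.
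Each is stated where it is used.
No chain complex, gluing theorem, Gromov compactness theorem, or spectral invariant is needed, and no result of \cite{GL2} or \cite{AI1} is assumed.

\subsection{Sources of the ideas.}
Describing a chord by its midpoint and its difference goes back to Vaughan (see \cite{meyerson}) and Hugelmeyer \cite{hugelmeyer}, and the symplectic meaning of these coordinates is from \cite{GL1}.
Formula \eqref{e:pointwise} expresses the fact, basic to \cite{GL2}, that rotating chords is the Hamiltonian flow of $|\delta|^2$; related area identities appear in \cite{tao,schwartz}.
The approximation in Section \ref{sec:inscriptions} and the idea of Lemma \ref{lem:shrinkout} are those of \cite[Section 5]{GL2}.
Continuing a holomorphic disc under an area bound is Gromov's method \cite{gromov}.
Oh used it with a long neck to find Lagrangian intersections \cite{oh}, and Akveld and Salamon studied discs with boundary on a loop of Lagrangians \cite{AS}.
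Degree theory was applied to nonlinear Riemann--Hilbert problems by A.~I.~Shnirelman \cite{shnirelman}.
The link between degree and the $H^{1/2}$ norm is due to Boutet de Monvel and Gabber (see \cite{BN}), and Lemma \ref{lem:regularity} is a variant of regularity results for unimodular functions from the theory of Hankel operators \cite{PK}.

\section{Twisted Riemann maps.}
\label{sec:twisted}

Here we set up the boundary value problem and solve it.
Throughout this section $\psi$ is holomorphic and injective near the closed unit disc $\ol\bD$, with $\psi(0)=0$.
We write $\gamma$ for the curve $\gamma(t)=\psi(e^{it})$ and for its image, and $A$ for the area it encloses.

\subsection{Twists.}
Identify $\bT=\bR/2\pi\bZ$ with $\partial\bD$ by $t\mapsto e^{it}$.
Let $H^r$ be the Sobolev space of functions $\bT\to\bC$ with norm $\|f\|_r^2=\sum_k(1+k^2)^r|\hat f(k)|^2$, and write $\|\cdot\|$ for the norm of $L^2=H^0$.
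Recall that multiplication is continuous on $H^1$ and that $H^1$ embeds compactly in $C^0$.

A {\em twist} is a smooth nondecreasing function $\alpha\colon\bR\to\bR$ with $\alpha(t+\pi)=\alpha(t)+\pi$.
Given a twist, each $f\in L^2$ determines functions $m$ and $\delta$ of period $\pi$ by
\begin{equation}
\label{e:chord}
f=m+e^{i\alpha}\delta,\qquad f(\cdot+\pi)=m-e^{i\alpha}\delta .
\end{equation}
Call $f$ {\em $\alpha$-holomorphic} if $\hat m(k)=0$ for $k\le0$ and $\hat\delta(k)=0$ for $k<0$.
Then $m$ and $\delta$ extend to even holomorphic functions on $\bD$, continuous on $\ol\bD$ if $f\in H^1$.
Their arguments will always be points of $\ol\bD$; note the normalization $m(0)=0$.
Put $u=(m,\delta)$, and define the {\em energy} of $S\subset\bD$ by
\[
E(S)=\int_S|u'|^2,\qquad\text{so that}\qquad E(\bD)=\pi\sum_{k>0}k\big(|\hat m(k)|^2+|\hat\delta(k)|^2\big).
\]

\begin{defin}[Twisted Riemann map]
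An {\em $\alpha$-twisted Riemann map} of $\gamma$ is an $\alpha$-holomorphic function of the form $f(t)=\gamma(t+h(t))$ with $h\in H^1$ real-valued.
It is {\em balanced} if $h(0)=h(\pi)$.
\end{defin}

\begin{thm}[Existence]
\label{thm:existence}
For every twist $\alpha$, the curve $\gamma$ has a balanced $\alpha$-twisted Riemann map.
\end{thm}

The proof takes up the rest of this section.
Let $\lambda=\frac12\operatorname{Im}(\bar z\,dz)$, a primitive of the area form.

\begin{lem}[Area identity]
\label{lem:area}
If $f\in H^1$ is $\alpha$-holomorphic and maps $\bT$ to $\gamma$ with degree $\kappa$, then
\[
\kappa A=E(\bD)+\int_0^\pi|\delta|^2\,d\alpha .
\]
\end{lem}

\begin{proof}
Substituting \eqref{e:chord} and cancelling the cross terms gives, on $\bT$,
\begin{equation}
\label{e:pointwise}
f^*\lambda+f(\cdot+\pi)^*\lambda=2m^*\lambda+2\delta^*\lambda+|\delta|^2\,d\alpha .
\end{equation}
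Integrate over $[0,\pi]$.
The left side gives $\int_\bT f^*\lambda=\kappa A$.
The first two terms on the right give $\int_\bT(m^*\lambda+\delta^*\lambda)=E(\bD)$.
\end{proof}

\subsection{Regularity.}
Let $\Pi$ be the projection onto the Fourier modes $k\le0$, and let $[\Pi,G]$ be its commutator with multiplication by a bounded function $G$.

\begin{lem}[Commutators]
\label{lem:commutator}
For $r\ge0$, the Hilbert--Schmidt norm of $[\Pi,G]\colon L^2\to H^r$ is at most $\|G\|_{r+1/2}$.
If $G\in H^1$, then $[\Pi,G]\colon H^1\to H^1$ is compact.
\end{lem}

\begin{proof}
The $(k,l)$ matrix entry of $[\Pi,G]$ is $\pm\hat G(k-l)$ if exactly one of $k,l$ is positive, and zero otherwise.
There are $|j|$ such pairs with $k-l=j$, and each has $|k|\le|j|$.
This gives the first claim.
For the second, approximate $G$ in $H^1$ by trigonometric polynomials, whose commutators have finite rank.
\end{proof}

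The next lemma says that a function with values in $\gamma$ is controlled by half of its Fourier series.

\begin{lem}[Regularity]
\label{lem:regularity}
Let $K\subset H^{1/2}$ be a compact set of functions which take values in $\gamma$ almost everywhere.
If $\Pi K$ is a precompact subset of $H^1$, then so is $K$.
\end{lem}

\begin{proof}
Since $\gamma$ is smoothly embedded, the function $\chi(z,w)=(\bar z-\bar w)/(z-w)$ extends smoothly over the diagonal of $\gamma\times\gamma$.
In particular it is Lipschitz, and $|\chi|=1$.
For $(f,\tau)\in K\times\bT$, put $F=(f(\cdot+\tau),f)$ and $G=\chi\circ F$.

We claim that $G\in H^{1/2}$ depends continuously on $(f,\tau)$.
Certainly $F$ does.
Recall that $\sum|k||\hat G(k)|^2$ is a constant multiple of the squared $L^2(\bT^2)$ norm of the divided difference $(G(t)-G(t'))/(e^{it}-e^{it'})$.
If $F_n\to F$ in $H^{1/2}$, then any subsequence has a further one with $G_n\to G$ almost everywhere.
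The divided differences of $G_n$ are dominated by a constant times those of $F_n$, which converge in $L^2(\bT^2)$.
Dominated convergence proves the claim.

By Lemma \ref{lem:commutator}, the operators $[\Pi,G]$ therefore form a norm-compact set of compact operators on $L^2$.
So if $S_N$ is the projection onto the modes $|k|\le N$, there are $N$ and $C$, independent of $(f,\tau)$, such that
\[
\|[\Pi,G]v\|\le\tfrac12\|v\|+C\|S_Nv\|\qquad\text{for all }v\in L^2 .
\]
For $0<\tau<1$, the difference quotient $v=(f(\cdot+\tau)-f)/\tau$ satisfies $\bar v=Gv$, and hence
\begin{equation}
\label{e:reflect}
\Pi\bar v=G\,\Pi v+[\Pi,G]v .
\end{equation}
The positive modes of $v$ are the conjugates of the negative modes of $\bar v$, so
\[
\|v\|\le\|\Pi v\|+\|\Pi\bar v\|\le2\|\Pi v\|+\tfrac12\|v\|+C\|S_Nv\| .
\]
Here $\|\Pi v\|\le\|\Pi f\|_1$ and $\|S_Nv\|\le N\|f\|$.
The difference quotients are thus uniformly bounded in $L^2$.
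Hence $K$ is a bounded subset of $H^1$, and so is precompact in $C^0$.

Now \eqref{e:reflect} also holds for $v=f'$ and $G=\chi(f,f)$, because $f'$ is tangent to $\gamma$.
As $f$ ranges over $K$, the function $G$ stays in a compact subset of $C^0$, while $\Pi v=(\Pi f)'$ and $[\Pi,G]v$ stay in compact subsets of $L^2$.
The same then holds in $L^2$ for $\Pi\bar v$, and therefore for $v$.
\end{proof}

\subsection{Compactness.}
Fix a twist $\alpha$, and join it to the identity by the twists $\alpha_s(t)=(1-s)t+s\alpha(t)$, $0\le s\le1$.
Define $U_sf=m+e^{it}\delta$, where $m$ and $\delta$ are formed using $\alpha_s$.
The operator $U_s$ fixes the part of $f$ with even modes and multiplies the part with odd modes by the $\pi$-periodic function $e^{i(t-\alpha_s)}$.
It is therefore invertible on $H^1$, it commutes with translation by $\pi$, and $U_0$ is the identity.
Moreover, $f$ is $\alpha_s$-holomorphic exactly when $\Pi U_sf=0$.

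Let $X_c$ be the affine space of real functions in $H^1$ with mean $c$, and let $Y=\Pi H^1$.
The $\alpha_s$-twisted Riemann maps correspond to the zeros of
\[
\Phi_s(h)=\Pi U_s\big(\gamma(t+h(t))\big)\in Y,
\]
which is a smooth function of $s$ and of the real function $h\in H^1$.

\begin{prop}[Compactness]
\label{prop:compact}
The pairs $(s,h)$ with $\Phi_s(h)=0$ and $h\in X_c$ for some $c\in[0,\pi]$ form a compact subset of $[0,1]\times H^1$.
\end{prop}

\begin{proof}
The set is closed.
Take a sequence $(s_n,h_n)$ in it, with associated $f_n$, $u_n=(m_n,\delta_n)$, and $E_n$.
The $u_n$ are uniformly bounded by \eqref{e:chord}, and $E_n(\bD)\le A$ by Lemma \ref{lem:area}, so they are bounded in $H^{1/2}$.
Pass to a subsequence along which $s_n\to s$, and $u_n\to u=(m,\delta)$ weakly in $H^{1/2}$, strongly in $L^2$, and almost everywhere.
Then $f=m+e^{i\alpha_s}\delta\in H^{1/2}$ is $\alpha_s$-holomorphic and takes values in $\gamma$ almost everywhere.
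Since $\Pi m=0$ and $\Pi\delta=\delta(0)$,
\begin{equation}
\label{e:negative}
\Pi f=[\Pi,e^{i\alpha_s}]\delta+\delta(0)e^{i\alpha_s},
\end{equation}
and likewise for $f_n$.
Lemma \ref{lem:commutator} with $r=1$ now shows that $\Pi f\in H^1$ and that $\Pi f_n\to\Pi f$ in $H^1$.

Lemma \ref{lem:regularity} with $K=\{f\}$ gives $f\in H^1$, so $f$ has a degree $\kappa\in\bZ$.
The integrals $\int_0^\pi|\delta_n|^2d\alpha_{s_n}$ converge to $\int_0^\pi|\delta|^2d\alpha_s$, and energy is weakly lower semicontinuous.
Applying Lemma \ref{lem:area} to $f$ and to $f_n$, we find
\[
\kappa A=E(\bD)+\int_0^\pi|\delta|^2\,d\alpha_s\le A .
\]
If the middle expression vanished, then $u$ would be constant, with $\delta=0$ and $m=m(0)=0$.
This is impossible because $0\notin\gamma$.
So it is positive, which forces $\kappa=1$ and hence $E_n(\bD)\to E(\bD)$.

Weak convergence and convergence of norms now give $u_n\to u$, and so $f_n\to f$, strongly in $H^{1/2}$.
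Lemma \ref{lem:regularity} with $K=\{f,f_1,f_2,\dots\}$ improves this to convergence in $H^1$.
Thus $e^{i(t+h_n)}=\psi^{-1}\circ f_n$ converges in $H^1$, so $h_n'$ converges in $L^2$.
The means of the $h_n$ are bounded, so a subsequence of $h_n$ converges in $H^1$.
\end{proof}

\subsection{Counting solutions.}
A bounded operator between Banach spaces with finite-dimensional kernel and closed range has an index in $\bZ\cup\{-\infty\}$, and this index is locally constant in the operator norm \cite[Theorem IV.5.17]{kato}.

\begin{lem}[Index]
\label{lem:index}
Each $\Phi_s\colon X_c\to Y$ is Fredholm of index $0$.
The only zero of $\Phi_0\colon X_0\to Y$ is $h=0$, and the derivative there is invertible.
\end{lem}

\begin{proof}
The derivative at $h$ sends $\xi\in X_0$ to $\Pi U_s(\Gamma\xi)$, where $\Gamma=\gamma'(t+h)\in H^1$ vanishes nowhere.
By Lemma \ref{lem:commutator}, this differs from $U_s(\Gamma\,\Pi\xi)$ by a compact operator $X_0\to H^1$.
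The map $\xi\mapsto U_s(\Gamma\,\Pi\xi)$ is bounded below, since $\|\Pi\xi\|_1=\|\xi\|_1/\sqrt2$ for $\xi\in X_0$.
So the derivative has finite-dimensional kernel and closed range, and its index does not depend on $(s,h)$.

At $(s,h)=(0,0)$ we have $\Gamma=e^{it}q$, where $q=i\psi'$ and $1/q$ are holomorphic near $\ol\bD$.
Multiplication by $q^{\pm1}$ preserves $\ker\Pi$, so the derivative is the composite of $\xi\mapsto\Pi(e^{it}\xi)$ and $y\mapsto\Pi(qy)$.
The first is an isomorphism $X_0\to Y$, because a real function of mean zero is freely determined by its negative modes.
The second has inverse $y\mapsto\Pi(y/q)$.
Hence this derivative is invertible, and the index is $0$.

Finally, suppose that $\Phi_0(h)=0$.
Then $\gamma(t+h(t))$ extends to a holomorphic function on $\bD$ vanishing at $0$.
By the argument principle, the extension takes each value inside $\gamma$ once and no value outside; being open, it takes no value on $\gamma$.
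It is therefore $\psi$ composed with a rotation, so $h$ is constant.
\end{proof}

We use Smale's degree \cite{smale} in its local form.
Let $\Phi$ be a smooth Fredholm map of index $0$ between separable real Banach spaces, and let $Z$ be a compact, relatively open subset of $\Phi^{-1}(0)$.
Then $\Phi$ is proper on a closed neighborhood of $Z$ containing no other zeros.
The number of preimages in that neighborhood of a regular value sufficiently near $0$ has a well-defined parity $\deg(\Phi,Z)\in\bZ/2$.
If a smooth one-parameter family of such maps is given, together with a compact, relatively open subset of its total zero set, then all slices of that subset have the same degree.

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $Z(c)$ be the zero set of $\Phi_1$ in $X_c$.
Varying $s$ and applying Proposition \ref{prop:compact} and Lemma \ref{lem:index}, we get $\deg(\Phi_1,Z(0))=1$.

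Suppose that no zero of $\Phi_1$ is balanced.
Then the sign of $h(\pi)-h(0)$ splits the compact set $\bigcup_{0\le c\le\pi}Z(c)$ into two open and closed pieces, with slices $Z_+(c)$ and $Z_-(c)$.
Identifying $X_c$ with $X_0$ by translation and varying $c$, we get
\[
\deg(\Phi_1,Z_+(0))=\deg(\Phi_1,Z_+(\pi)).
\]
The affine isomorphism $X_0\to X_\pi$, $h\mapsto h(\cdot+\pi)+\pi$, replaces $f$ by $f(\cdot+\pi)$, and so replaces $\Phi_1(h)$ by its translate by $\pi$.
It also reverses the sign of $h(\pi)-h(0)$.
Hence
\[
\deg(\Phi_1,Z_-(0))=\deg(\Phi_1,Z_+(\pi)).
\]
Adding the two equations gives $\deg(\Phi_1,Z(0))=0$, a contradiction.
\end{proof}

\section{Actions and cuts.}
\label{sec:actions}

Let $f$ be an $\alpha$-twisted Riemann map, with the notation of Section \ref{sec:twisted}.
For $0<\rho\le1/2$, put $D_\rho=\{\zeta\in\bD:|\zeta-1|<\rho\}$.
Its boundary consists of an arc $J_\rho=[-t_\rho,t_\rho]\subset\bT$, where $\rho\le t_\rho\le3\rho/2$, and a circular arc $C_\rho$ through the point $1-\rho$, which we call a {\em cut}.
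Let $\ell(\rho)$ be the length of the path $u|_{C_\rho}$, and define the {\em action} of the cut by
\[
\cA(\rho)=2E(D_\rho)+\int_{J_\rho}|\delta|^2\,d\alpha .
\]

\begin{prop}[Properties of cuts]
\label{prop:cuts}
The following hold.
\begin{itemize}
\item \emph{Length--area.} If $0<a<b\le1/2$, then $\ell(\rho)^2\log(b/a)\le\pi E(D_b\setminus D_a)$ for some $\rho\in[a,b]$.
\item \emph{Energy bounds.} $2E(D_\rho)\le\cA(\rho)\le A-E\big(\bD\setminus(D_\rho\cup-D_\rho)\big)$.
\item \emph{Boundary formula.} With $C_\rho$ oriented as part of $\partial D_\rho$,
\[
\cA(\rho)=\int_{J_\rho}f^*\lambda+\int_{J_\rho+\pi}f^*\lambda+2\int_{C_\rho}(m^*\lambda+\delta^*\lambda).
\]
\end{itemize}
\end{prop}

\begin{proof}
The Cauchy--Schwarz inequality gives $\ell(\rho)^2/\rho\le\pi\int_{C_\rho}|u'|^2\,|d\zeta|$, and integrating over $[a,b]$ proves the first property.
The second follows from Lemma \ref{lem:area}, because $u$ is even and $|\delta|^2d\alpha$ is nonnegative with period $\pi$.
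For the third, integrate \eqref{e:pointwise} over $J_\rho$ and use Stokes' formula
\[
E(D_\rho)=\int_{\partial D_\rho}(m^*\lambda+\delta^*\lambda).
\]
This formula holds for the Taylor polynomials of $u$, which converge to $u$ in $H^1$.
It passes to the limit because $|g'(\zeta)|\le\|g\|_1(1-|\zeta|^2)^{-1/2}$ for holomorphic $g$, and this bound is integrable along $C_\rho$.
\end{proof}

We also record the mean value inequality: if $B\subset\bD$ is a disc with center $\zeta$ and radius $r$, then
\begin{equation}
\label{e:mean}
\pi r^2|u'(\zeta)|^2\le E(B).
\end{equation}

\section{Inscriptions.}
\label{sec:inscriptions}

From now on $\gamma$ is a rectifiable Jordan curve enclosing area $A$, translated so that it surrounds $0$, and $\theta\in(0,\pi)$ is fixed.
Let $\psi$ be a Riemann map from $\bD$ onto the inside of $\gamma$ with $\psi(0)=0$.
By Carath\'eodory's theorem, $\psi$ extends to a homeomorphism of the closures, and we parametrize the curve by $\gamma(t)=\psi(e^{it})$.
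By the Riesz--Privalov theorem, rectifiability implies $\sup_{r<1}\int_\bT|\psi'(re^{it})|\,dt<\infty$.
For these two results see \cite[Theorems 2.6 and 6.8]{pommerenke}.
The analytic curves
\[
\gamma_n(t)=\psi\big((1-\tfrac1n)e^{it}\big),\qquad n\ge6,
\]
therefore converge uniformly to $\gamma$, have bounded lengths, and enclose areas $A_n$ increasing to $A$.

Suppose that $p_n,q_n\in\gamma_n$ and $|p_n-q_n|\to0$.
Since $\gamma$ is injective on $\bT$, the distance between their parameters tends to $0$.
So they are joined by arcs $\sigma_n\subset\gamma_n$ whose diameters tend to $0$, which we call {\em short arcs}.
The length bound gives
\begin{equation}
\label{e:short}
2\int_{\sigma_n}\lambda=\operatorname{Im}\int_{\sigma_n}(\bar z-\bar p_n)\,dz+\operatorname{Im}\big(\bar p_n(q_n-p_n)\big)\longrightarrow0 .
\end{equation}
This is our only use of rectifiability.

Put $\eps_n=n^{-3}$, and choose a twist $\alpha_n$ with
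\[
\alpha_n=0\ \text{ on }[-1,3\eps_n],\qquad\alpha_n=\theta\ \text{ on }[4\eps_n,1].
\]
This is possible since $\alpha_n$ can climb from $\theta$ to $\pi$ on $[1,\pi-1]$.
Theorem \ref{thm:existence} supplies a balanced $\alpha_n$-twisted Riemann map $f_n$ of $\gamma_n$, and we attach the subscript $n$ to the associated objects.
The maps $u_n$ are uniformly bounded on $\ol\bD$, by \eqref{e:chord} and the maximum principle.

A cut of radius $\rho\in[4\eps_n,1/2]$ has twist $0$ at one end and $\theta$ at the other, whereas for $\rho\le2\eps_n$ the twist vanishes on all of $J_\rho$.
We need one lemma for each kind of cut.

\begin{lem}[Shrinkout]
\label{lem:shrinkout}
Suppose that $\gamma$ inscribes no $\theta$-rectangle.
If $\rho_n\in[4\eps_n,1/2]$ and $\ell_n(\rho_n)\to0$, then every limit point $(m_*,\delta_*,\cA_*)$ of the bounded sequence
\[
\big(m_n(1-\rho_n),\ \delta_n(1-\rho_n),\ \cA_n(\rho_n)\big)
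\]
has $m_*\in\gamma$, $\delta_*=0$, and $\cA_*\in\{0,A\}$.
\end{lem}

\begin{proof}
Pass to a subsequence converging to the limit point.
The values of $u_n$ at both ends of $C_{\rho_n}$ tend to $(m_*,\delta_*)$.
By \eqref{e:chord}, the four endpoints of the two paths $f_n|_{J_{\rho_n}}$ and $f_n|_{J_{\rho_n}+\pi}$ tend to $m_*\pm\delta_*$ and $m_*\pm e^{i\theta}\delta_*$.
These points lie on $\gamma$, so the hypothesis forces $\delta_*=0$ and $m_*\in\gamma$.

Each of the two paths can therefore be closed up by a short arc to a loop in $\gamma_n$, and the integral of $\lambda$ over such a loop lies in $A_n\bZ$.
In the boundary formula, the integral over the cut is $O(\ell_n(\rho_n))$.
Together with \eqref{e:short}, this shows that the distance from $\cA_n(\rho_n)$ to $A_n\bZ$ tends to $0$.
Since $0\le\cA_n(\rho_n)\le A_n$, we conclude that $\cA_*\in\{0,A\}$.
\end{proof}

\begin{lem}[Small images]
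\label{lem:small}
If $0<\rho_n\le2\eps_n$, $\ell_n(\rho_n)\to0$, and $E_n(D_{\rho_n})\to0$, then the diameter of $u_n(\ol{D_{\rho_n}})$ tends to $0$.
\end{lem}

\begin{proof}
It suffices to treat each of the holomorphic functions $z_n=m_n\pm\delta_n$.
As $\alpha_n$ vanishes on $J_{\rho_n}$, the function $z_n$ maps this arc into $\gamma_n$.
The path $z_n|_{C_{\rho_n}}$ and a short arc joining its ends lie in a closed disc $B_n$ whose radius tends to $0$.
So the loop $z_n|_{\partial D_{\rho_n}}$ is the sum of a loop in $B_n$ and a loop in $\gamma_n$, the latter of some degree $\kappa_n$.

By the argument principle, a point off $\gamma_n\cup B_n$ has $\kappa_n$ preimages in $D_{\rho_n}$, counted with multiplicity, if it is inside $\gamma_n$, and none if it is outside.
Hence for large $n$,
\[
0\le\kappa_n\big(A_n-\area(B_n)\big)\le\int_{D_{\rho_n}}|z_n'|^2\le2E_n(D_{\rho_n})\longrightarrow0 .
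\]
So eventually $\kappa_n=0$, and then $z_n(D_{\rho_n})\setminus B_n\subset\gamma_n$.
If $z_n$ is nonconstant, this set is open, hence empty.
If $z_n$ is constant, its value lies in $B_n$.
Either way $z_n(\ol{D_{\rho_n}})\subset B_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\gamma$ inscribes no $\theta$-rectangle.
Since $E_n(\bD)\le A$, the length--area property provides $\rho_n\in[n^{-2},n^{-1}]$ with $\ell_n(\rho_n)^2\le\pi A/\log n$.
By Lemma \ref{lem:shrinkout}, we may pass to a subsequence along which $\cA_n(\rho_n)$ tends either to $A$ or to $0$.

\smallskip
\emph{Case 1: $\cA_n(\rho_n)\to A$.}
By the energy bounds, the energy outside $D_{\rho_n}\cup-D_{\rho_n}$ tends to $0$.
Since $\rho_n\to0$ and $m_n(0)=0$, inequality \eqref{e:mean} shows that $m_n\to0$ uniformly on compact subsets of $\bD$.
The length--area property also provides $\rho_n'\in[1/4,1/2]$ with $\ell_n(\rho_n')\to0$.
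Then $m_n(1-\rho_n')\to0$, and Lemma \ref{lem:shrinkout} gives $0\in\gamma$.
But $0$ lies inside $\gamma$.

\smallskip
\emph{Case 2: $\cA_n(\rho_n)\to0$.}
Since $6\eps_n\le\rho_n$, the energy bounds give $E_n(D_{6\eps_n})\to0$.
The length--area property provides $\rho_n'\in[\eps_n,2\eps_n]$ and $\rho_n''\in[4\eps_n,5\eps_n]$ with $\ell_n(\rho_n')\to0$ and $\ell_n(\rho_n'')\to0$.
Write
\[
\delta_n(1)=\big(\delta_n(1)-\delta_n(1-\rho_n')\big)+\big(\delta_n(1-\rho_n')-\delta_n(1-\rho_n'')\big)+\delta_n(1-\rho_n'').
\]
The first term tends to $0$ by Lemma \ref{lem:small}, and the third by Lemma \ref{lem:shrinkout}.
A disc of radius $\eps_n$ centered on the segment $[1-5\eps_n,1-\eps_n]$ lies in $D_{6\eps_n}$, so by \eqref{e:mean} the second term has modulus at most $4\sqrt{E_n(D_{6\eps_n})/\pi}$.
Thus $\delta_n(1)\to0$.
But $f_n$ is balanced, so with $\tau_n=h_n(0)=h_n(\pi)$ we have
\[
2\delta_n(1)=f_n(0)-f_n(\pi)=\gamma_n(\tau_n)-\gamma_n(\tau_n+\pi).
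\]
A limit point $\tau\in\bT$ of the $\tau_n$ then satisfies $\gamma(\tau)=\gamma(\tau+\pi)$, contrary to the injectivity of $\gamma$.

\smallskip
Both cases are impossible, so $\gamma$ inscribes a $\theta$-rectangle.
\end{proof}

\end{document}
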